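\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Twinned polycrystals of sticky spheres]{Emergence of twinned polycrystals\\ for sticky spheres in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Long-range order is established for the Heitmann--Radin sticky-sphere model in dimension three, with no reference lattice and no three-body term. Twin boundaries and stacking faults cost no energy in this model, so the energy does not control the area of the grain boundaries. We show that in every packing of $n$ congruent balls with $6n-\E$ contacts, $M\le\E$ crystal orientations account for all but $C\E^{3/2}/\sqrt M$ contacts, which is optimal up to the constant. When $\E=O(n^{2/3})$, and in particular for ground states, we prove compactness in the discrete-to-continuum passage: the limits are polycrystals in which at most two orientations, twins of each other, coexist at a point. We also prove that all but $\varepsilon n$ centres lie exactly on a bounded number of cubic lattices of mesh at least $c(\log n)^{-11}$. Hence ground states have a diffraction peak of intensity of order $n^2$.
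\end{abstract}

\maketitle

\section{Introduction}

The crystallization problem asks why many particles interacting through a radial potential arrange themselves in an ordered way at zero temperature (see \cite{BL}). The simplest potential for which it can be posed is that of Heitmann and Radin \cite{HR}: the particles are congruent hard balls, and every touching pair lowers the energy by one. Ground states are then the packings of $n$ balls with the largest number of contacts, whose study goes back to Erd\H{o}s (see \cite{BK}).

In the plane the model is well understood. The maximal number of contacts was found in \cite{Har}, ground states are subsets of the triangular lattice \cite{HR}, and after scaling they converge to a hexagon \cite{AFS}. Configurations whose energy exceeds the bulk value by a surface-order term form \emph{polycrystals}. Compactness for the orientations of the grains was proved in \cite{DNP}, and for orientations and translations, together with the $\Gamma$-limit, in \cite{FKS}.

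In space a ball touches at most twelve others, so a packing $X$ of $n$ balls has $6n-\E(X)$ contacts for some $\E(X)\ge0$. For ground states $\E$ is of order $n^{2/3}$; we refer to \cite{BR} for the lower bound $0.926\,n^{2/3}$ and to \cite{St} for recent results on small clusters and lattice packings. Hales \cite{Ha} (see also \cite{BS}) proved that a packing in which \emph{every} ball touches twelve others consists of hexagonal layers. This determines the surroundings of most balls of a ground state up to a bounded distance, but it does not relate balls at distance of order $n^{1/3}$. The other three-dimensional results that we know of modify the model. The Wulff shape is derived in \cite{CKL} on a prescribed lattice, and the face-centred cubic (fcc) lattice is selected in \cite{FT} with the help of a three-body term. The work closest to ours is \cite{KZ}, where the theory of \cite{FKS} is extended to every dimension for a class of rigid interactions in which a grain boundary costs as much as two free surfaces.

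The arguments of \cite{DNP,FKS,KZ} rely on the fact that the energy bounds the size of the interfaces between grains. For sticky spheres this is false. If an fcc crystal is reflected across one of its hexagonal layers, no contact is lost along the resulting \emph{twin boundary}. A cluster with $\E=O(n^{2/3})$ may therefore contain twin boundaries of total area of order $n$. Moreover, each grain can be twinned along four families of planes, and repeated twinning produces infinitely many orientations and translations. It is thus not clear a priori that any order survives on the scale of the cluster. The purpose of this paper is to prove that it does.

We obtain three results (see Section \ref{sec:results}). Theorem \ref{thm:orient} is an optimal estimate on \emph{orientational order}, valid for all finite packings. It uses the fact that the orientations reachable by twinning form a tree, an observation that goes back to \'Swierczkowski's work on chains of tetrahedra \cite{Sw} and is familiar in crystallography \cite{RMRK}. The region occupied by a branch of this tree has no perimeter bound, but its derivatives along one plane are controlled by the energy, and two such regions cannot cross. This is in the spirit of the rigidity of laminates in martensitic phase transitions \cite{DM,Ki}, here with infinitely many phases and no interfacial energy.

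Theorem \ref{thm:compact} is the corresponding \emph{compactness} result. In contrast with the planar case the orientation may oscillate, and the limit is described by volume fractions.

Theorem \ref{thm:position} concerns \emph{positional order}, which does not follow from orientational order, since a twinned lamella of negligible volume shifts the whole crystal behind it. We construct a family of vector fields, depending on the local lattice through an arithmetic condition modulo $3$, that are divergence free across every twin boundary. They play the role of the entropies in the Aviles--Giga problem \cite{DKMO,JK}. They allow us to propagate positional information from a scale $\rho$ to a scale almost as large as $(\rho n^{1/3})^{1/2}$, at the price of refining the lattice by a fixed factor. After $O(\log\log n)$ steps the size of the cluster is reached.

The refinements are responsible for a logarithmic factor in Theorem \ref{thm:position}. We expect that it can be removed, but we have not been able to do so. We also do not identify the surface energy density or the limit shape of ground states.

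\subsection{Paper organization}
Section \ref{sec:setting} contains the model and the statements. In Section \ref{sec:field} we associate a lattice-valued function with a packing. Section \ref{sec:rigidity} is devoted to the rigidity of orientations and Section \ref{sec:laws} to the rigidity of translations. The main theorems are proved in Section \ref{sec:proofs}. Two auxiliary lemmas are proved in the Appendix.

\section{Mathematical setting and main results}\label{sec:setting}

Throughout, $C$ and $c$ are positive absolute constants that may change from line to line, $B(z,r)$ is an open ball, $|A|$ is the Lebesgue measure of $A$, and $\chi_A$ is its characteristic function. For functions of bounded variation we refer to \cite{AFP}.

\subsection{Configurations and energy}
It is convenient to take balls of diameter $\sqrt2$. A \emph{packing} is a nonempty set $X\subset\R^3$ whose points are at mutual distance at least $\sqrt2$. Two points at distance exactly $\sqrt2$ are \emph{neighbours} and form a \emph{contact}. The \emph{excess energy} of a finite packing is the positive integer
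$$
\E(X):=6\,\#X-\#\{\text{contacts of }X\}=\frac12\sum_{x\in X}\big(12-\#\{\text{neighbours of }x\}\big).
$$
A \emph{ground state} minimizes $\E$ among the packings of the same cardinality.

\subsection{Orientations and twins}
Let $D_3:=\{x\in\Z^3: x_1+x_2+x_3\text{ is even}\}$. Taking $n$ points of $D_3$ closest to the origin shows that ground states satisfy
\begin{equation}\label{ground}
\E(X)\le Cn^{2/3}.
\end{equation}
An \emph{orientation} is a set $L=gD_3$ with $g\in O(3)$, and an \emph{fcc lattice} is a translate of an orientation. The \emph{roots} of $L$ are its twelve vectors of length $\sqrt2$, its \emph{axes} are the four lines spanned by $g(1,\pm1,\pm1)$, and $L^\sharp:=g\Z^3$. These objects do not depend on the choice of $g$, because the symmetries of $D_3$ are the signed permutation matrices.

The \emph{twin} of $L$ along an axis with unit vector $\nu$ is $L':=\sigma_\nu L$, where $\sigma_\nu:=I-2\nu\otimes\nu$. The relation is symmetric. Since $3\sigma_\nu$ is an integer matrix for every axis of $D_3$, twins satisfy
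\begin{equation}\label{three}
3L^\sharp\subset L'^\sharp,\qquad 3L'^\sharp\subset L^\sharp .
\end{equation}
The \emph{twin graph} has the orientations as vertices and the pairs of twins as edges. By Lemma \ref{lem:tree}, each of its components is a $4$-regular tree.

A \emph{Barlow packing} is a close-packed stacking of hexagonal layers. Consecutive layers are at distance $2/\sqrt3$ and lie in a unique fcc lattice, which we call the lattice of the slab between them. The lattices of two adjacent slabs are equal or are mirror images in the common layer. Every point of $\R^3$ is within distance $1$ of a Barlow packing.

\subsection{Setting with Radon measures}
A \emph{tetrahedron} of $X$ is a set $T$ of four mutual neighbours. Its edges generate an orientation $L(T)$, and we denote its barycentre by $b(T)$. If $\#X=n$, the empirical measure of the orientation $L$ is
$$
\lambda_X^L:=\frac1{2n}\sum_{T:\,L(T)=L}\delta_{b(T)/n^{1/3}} .
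$$

\subsection{Main results}\label{sec:results}

\begin{theorem}[Orientational order]\label{thm:orient}
For every finite packing $X$ and every integer $1\le M\le\E(X)$ there are orientations $L_1,\dots,L_M$ such that all but at most
$$
C\,\E(X)^{3/2}M^{-1/2}
$$
contacts $\{x,y\}$ of $X$ satisfy $x-y\in L_1\cup\dots\cup L_M$.
\end{theorem}

\begin{remark}
The estimate is optimal for every $M$. Let $X$ consist of $2M$ distant and generically rotated copies of a round piece of $D_3$ with $s$ points, $s$ large. Then $2M\le\E(X)\le CMs^{2/3}$, and each of $12M$ directions carries at least $s/2$ contacts. As $M$ orientations account for at most $6M$ directions, at least $3Ms\ge c\,\E(X)^{3/2}M^{-1/2}$ contacts are left out.
\end{remark}

\begin{theorem}[Compactness]\label{thm:compact}
Let $X_n$ be packings with $\#X_n=n$ and $\E(X_n)\le Kn^{2/3}$. Up to a subsequence, there are a set $\Omega\subset\R^3$ of perimeter at most $CK$, measurable functions $\theta_i:\R^3\to[0,1]$, and, for each $n$, distinct orientations $L_n^i$, $i\in\N$, such that
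$$
\frac1n\sum_{x\in X_n}\delta_{x/n^{1/3}}\stackrel{*}{\rightharpoonup}\frac12\chi_\Omega,\qquad
\lambda_{X_n}^{L_n^i}\stackrel{*}{\rightharpoonup}\frac12\theta_i,\qquad L_n^i\to L^i .
$$
Call $i$ and $j$ adjacent if $L_n^i$ and $L_n^j$ are twins for all large $n$. In that case their twinning axes converge to a line $\R\nu_{ij}$. Moreover:
\begin{itemize}
\item[(i)] $\sum_i\theta_i=\chi_\Omega$ almost everywhere.
\item[(ii)] At almost every point at most two of the $\theta_i$ are positive, and if two are, then their indices are adjacent.
\item[(iii)] There is a measure $\mu_\infty$ of mass at most $CK$ with the following property. If $i,j$ are adjacent, and $I$ is the set of indices $l$ such that, for all large $n$, the twin graph has a simple path from $L_n^i$ to $L_n^l$ passing through $L_n^j$, then
$$
\Big|D_\tau\sum_{l\in I}\theta_l\Big|\le\mu_\infty\qquad\text{for every unit vector }\tau\perp\nu_{ij}.
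$$
\end{itemize}
\end{theorem}

Assertion (i) says that no mass is lost to grains of vanishing volume. In (iii) the derivative along $\nu_{ij}$ cannot be controlled, as the stacking sequence of a Barlow packing is arbitrary.

\begin{theorem}[Positional order]\label{thm:position}
Let $X$ be a packing with $n\ge2$ points and let $\varepsilon\in(0,1)$. There is an integer $j\ge1$ with $3^j\le C(\log n)^{11}$ such that all but at most $\varepsilon n$ points of $X$ lie in the union of at most
$$
C\varepsilon^{-6}\,\E(X)^3/n^2
$$
isometric copies of the lattice $3^{-j}\Z^3$.
\end{theorem}

Each such copy is the union of $2\cdot27^j\le C(\log n)^{33}$ parallel fcc lattices. In view of \eqref{ground}, the three theorems apply to ground states.

\begin{corollary}[Ground states]\label{cor}
Let $X$ be a ground state with $n\ge2$ points and let $\varepsilon\in(0,1)$.
\begin{itemize}
\item[(i)] All but $\varepsilon n$ contacts are parallel to one of at most $C\varepsilon^{-2}$ directions.
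\item[(ii)] There is $k\in\R^3$ with $1\le|k|\le C(\log n)^{11}$ such that $\big|\sum_{x\in X}e^{2\pi i k\cdot x}\big|^2\ge cn^2$.
\end{itemize}
\end{corollary}

\section{The lattice field}\label{sec:field}

Fix a finite packing $X$ and write $\E:=\E(X)$. At most $2\E$ points of $X$ have fewer than twelve neighbours. Let $r_0$ be the constant of Lemma \ref{lem:local}, and let the \emph{defect set} $Z$ be the union of the closed unit cubes of the grid $\Z^3$ at distance at most $r_0+2$ from one of these points. We set $\mu(A):=\mathcal H^2(A\cap\partial Z)$. Then
\begin{equation}\label{defects}
\mu(\R^3)+\big|\{\dist(\cdot,Z)\le3\}\big|+\#\{x\in X:\dist(x,Z)\le3\}\le C\E .
\end{equation}

We now define a function $\Lambda$ on $\R^3$ whose values are fcc lattices or $\emptyset$. Put $\Lambda(p):=\emptyset$ if $p\in Z$ or $\dist(p,X)>2$. For any other $p$, Lemma \ref{lem:local} shows that $X$ coincides in $B(p,4)$ with a Barlow packing, and in particular $\dist(p,X)\le1$. We let $\Lambda$ be the lattice of the slab on each open slab of that packing, within $B(p,1)\setminus Z$.

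Up to a null set this does not depend on the choices made. Indeed, the fcc lattice gives a tiling of space by regular tetrahedra and octahedra of edge $\sqrt2$. Any such solid has diameter at most $2<4/\sqrt3$. So if its vertices belong to a Barlow packing, it lies in a single slab, and its vertices affinely generate the lattice of that slab. Thus, for almost every $q\in B(p,1)\setminus Z$, there is such a solid containing $q$ with vertices in $X$, and each one generates $\Lambda(q)$.

We write $o(p):=\Lambda(p)-\Lambda(p)$ for the orientation of $\Lambda(p)$, and
$$
U_L:=\{o=L\},\qquad U:=\{\Lambda\ne\emptyset\}.
$$

\begin{lemma}\label{lem:field}
The function $\Lambda$ is constant on the cells of a finite polyhedral partition, $U$ is bounded, and $|U|\le C\#X$. Furthermore:
\begin{itemize}
\item[(a)] Outside $\partial Z$, the function $\Lambda$ jumps only between two fcc lattices that have a common point and twin orientations, and the interface is orthogonal to the twinning axis.
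\item[(b)] If $x\in X$ and $\dist(x,Z)>1$, the Voronoi cell of $x$ lies in $\overline{B(x,1)}$ and consists of two halves of volume $1$. On each half $\Lambda$ is a constant lattice containing $x$. Every neighbour of $x$ lies in one of these two lattices. There are eight tetrahedra at $x$, four for each half, with the orientation of that half.
\end{itemize}
\end{lemma}

\begin{proof}
Only (b) is not immediate from the construction. In a Barlow packing, the point nearest to a point of a slab belongs to one of the two bounding layers, because $1<2/\sqrt3$. Hence the part of the Voronoi cell of $x$ in each adjacent slab is the same as for the lattice of that slab. In an fcc lattice the Voronoi cell has volume $2$, each point lies in eight tetrahedra, and the point reflection in $x$ exchanges the two sides of a layer through $x$.
\end{proof}

For twins $L,L'$ with axis $\nu$, remove the edge $\{L,L'\}$ from the twin graph. The \emph{branch} $S(L,L')$ is the union of the sets $U_{L''}$ over all $L''$ in the component of $L'$. By Lemma \ref{lem:field}(a), outside $\partial Z$ its boundary is orthogonal to $\nu$. Therefore
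\begin{equation}\label{tangential}
|D_\tau\chi_{S(L,L')}|\le\mu\qquad\text{for every unit vector }\tau\perp\nu .
\end{equation}

\section{Rigidity of orientations}\label{sec:rigidity}

We begin by showing that two branches issuing from the same orientation cannot both be large in a ball with few defects.

\begin{lemma}\label{lem:cross}
Let $L',L''$ be distinct twins of $L$, and set $S:=S(L,L')$, $S':=S(L,L'')$. Then for all $z\in\R^3$ and $r>0$,
$$
\min\big\{|S\cap B(z,r)|,\,|S'\cap B(z,r)|\big\}\le Cr\mu(B(z,Cr)).
$$
\end{lemma}

\begin{proof}
The sets $S,S'$ are disjoint, and their axes satisfy $\nu\cdot\nu'=\pm1/3$. Choose unit vectors $\tau_3\perp\nu,\nu'$, then $\tau_1\perp\nu,\tau_3$ and $\tau_2\perp\nu',\tau_3$. Let $Q$ be an open parallelepiped with edges of equal length parallel to $\tau_1,\tau_2,\tau_3$ such that $B(z,r)\subset Q\subset B(z,Cr)$, and let $Q_s:=Q\cap\{p\cdot\tau_3=s\}$.

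In $Q_s$ consider the maximal segments parallel to $\tau_1$ on which $\chi_S$ is not constant, and those parallel to $\tau_2$ on which $\chi_{S'}$ is not constant. Let $b(s)$ be the sum of the transversal measures of the two families. By \eqref{tangential}, $\int b(s)\,ds\le2\mu(Q)$. Every maximal segment parallel to $\tau_1$ meets every maximal segment parallel to $\tau_2$. So it is impossible that a family of positive measure of the former lies in $S$ and a family of positive measure of the latter lies in $S'$. Consequently, for almost every $s$,
$$
\min\{\mathcal H^2(S\cap Q_s),\mathcal H^2(S'\cap Q_s)\}\le Crb(s).
$$
The right-hand side is at most $C\mu(Q)$ for a set of nonempty sections $Q_s$ of positive measure. By \eqref{tangential} with $\tau=\tau_3$, each of the two areas has variation at most $\mu(Q)$ over the nonempty sections. Hence one of them is at most $C\mu(Q)$ for almost all $s$, and we conclude by integrating in $s$.
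\end{proof}

\begin{proposition}\label{prop:local}
There is an absolute constant $C_0\ge1$ such that, for every ball $B=B(z,r)$ and $B^*:=B(z,C_0r)$, one of the following holds:
\begin{itemize}
\item[(i)] $|B\cap U|\le C_0r\mu(B^*)$;
\item[(ii)] there are twins $L,L'$ with $|B\setminus(U_L\cup U_{L'})|\le C_0r\mu(B^*)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\delta:=r\mu(B(z,Cr))$, with $C$ as in Lemma \ref{lem:cross}. We may assume $\delta\le c|B|$ for a small $c$, since otherwise (i) holds for large $C_0$.

Divide $B$ into finitely many classes: $B\setminus U$ and, for each component of the twin graph, the set where $o$ belongs to that component. By Lemma \ref{lem:field}(a), any union of classes has perimeter at most $\mu(B)$ in $B$. By the Poincar\'e inequality its measure is thus at most $C\delta$ or at least $|B|-C\delta$. Adding the classes one at a time, we see that a single class $A$ has measure at least $|B|-C\delta$. If $A=B\setminus U$ we obtain (i).

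Otherwise $A$ corresponds to a tree. Choose a median of this tree for the weights $|U_L\cap B|$, that is, a vertex $L$ each of whose four branches meets $B$ in measure at most $|A|/2$. By Lemma \ref{lem:cross}, three of these branches meet $B$ in measure at most $C\delta$. Let $S(L,L')$ be the fourth. The branch $S(L',L)$ meets $B$ in measure at least $|A|/2>C\delta$. Applying Lemma \ref{lem:cross} at $L'$, we find that the other three branches issuing from $L'$ meet $B$ in measure at most $C\delta$. The six small branches cover $A\setminus(U_L\cup U_{L'})$, and (ii) follows.
\end{proof}

The dominant orientation may still drift from ball to ball through balls with very few defects. The next proof shows that each new orientation nevertheless has a definite cost.

\begin{proposition}\label{prop:volume}
For every integer $M\ge1$ there are orientations $L_1,\dots,L_M$ such that
$$
\big|U\setminus(U_{L_1}\cup\dots\cup U_{L_M})\big|\le C\E^{3/2}M^{-1/2}.
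$$
\end{proposition}

\begin{proof}
Fix $r>0$ and let $a_L(z):=|U_L\cap B(z,r)|/|B(z,r)|$, a continuous function with compact support. Call $L$ \emph{visible} if $\max a_L\ge1/3$, and set
$$
N_L:=\bigcup\big\{B(z,C_0r): a_L(z)\ge1/10\big\}.
$$

\textbf{Step 1.} We claim that $\mu(N_L)\ge\eta r^2$ for every visible $L$, where $\eta>0$ is a small absolute constant. Suppose not. Then, if $a_L(z)\ge1/10$, the error in Proposition \ref{prop:local} is at most $|B(z,r)|/100$. So at every such $z$ alternative (ii) holds, with a pair that contains $L$.

Choose $z_0$ with $a_L(z_0)=1/3$. Let $\{L,L'\}$ be the pair at $z_0$, let $\nu$ be its axis, and let $s(z)$ be the fraction of $B(z,r)$ occupied by $S(L,L')$. Then $|s(z_0)-2/3|\le1/100$. Fix a unit vector $\tau\perp\nu$, and let $z_1=z_0+T\tau$, $T>0$, be the first point of the half-line at which $a_L=1/10$. By \eqref{tangential},
$$
|s(z_1)-s(z_0)|\le\frac{C}{r^3}\int_0^T\mu(B(z_0+t\tau,r))\,dt\le\frac{C\mu(N_L)}{r^2}\le\frac1{100}.
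$$
Let $\{L,L''\}$ be the pair at $z_1$. If $L''\ne L'$, then $s(z_1)\le1/100$. If $L''=L'$, then $s(z_1)\ge89/100$. Both contradict $|s(z_1)-2/3|\le2/100$.

\textbf{Step 2.} If $p\in N_L$, then $U_L$ occupies a fixed fraction of $B(p,(C_0+1)r)$. Hence each point lies in at most $C$ of the sets $N_L$. By Step 1 and \eqref{defects}, the family $\mathcal V$ consisting of the visible orientations and their twins has at most $C\E/r^2$ elements.

The balls $B=B(z,r)$, $z\in r\Z^3$, cover $\R^3$. In each of them the part of $U$ where $o\notin\mathcal V$ has measure at most $Cr\mu(B^*)$. This is clear in case (i) of Proposition \ref{prop:local}, and also if $C_0r\mu(B^*)\ge|B|/3$. In the remaining case one of the two twins in (ii) is visible, so both belong to $\mathcal V$. Summing over $z$, we obtain $|U\cap\{o\notin\mathcal V\}|\le Cr\E$. It remains to take $r=C\sqrt{\E/M}$.
\end{proof}

\section{Rigidity of translations}\label{sec:laws}

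\subsection{Conservation laws}
Call $k\in\R^3$ \emph{admissible} if $|k|^2\in3\Z+2$. This condition is invariant under rotations. If an admissible $k$ belongs to $L^\sharp$, exactly one of its coordinates in $L^\sharp\simeq\Z^3$ is divisible by $3$. So there is a unique root $\kappa$ of $L$ with $k-\kappa\in3L^\sharp$. Exactly two roots of $L$, opposite to each other, are orthogonal to $\kappa$. We let $w_k(L)$ be one of them, and we put $w_k(L):=0$ if $k\notin L^\sharp$. Notice that, if $k\in o(p)^\sharp$, then $k\cdot\Lambda(p)$ is a well-defined element of $\R/\Z$.

\begin{lemma}\label{lem:laws}
Let $k$ be admissible. The signs of the vectors $w_k(L)$ can be chosen so that
\begin{equation}\label{flux}
w_k(L)\cdot\nu=w_k(L')\cdot\nu\qquad\text{for all twins $L,L'$ with axis $\nu$.}
\end{equation}
With this choice, for every $\phi:\R/\Z\to[-1,1]$ the field
$$
F(p):=\begin{cases}\phi(k\cdot\Lambda(p))\,w_k(o(p))&\text{if $p\in U$ and $k\in o(p)^\sharp$,}\\0&\text{otherwise}\end{cases}
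$$
satisfies $|\Div F|\le\sqrt2\,\mu$ in the sense of measures.
\end{lemma}

\begin{proof}
Let $k\in L^\sharp$. By symmetry we may assume $L=D_3$ and $\kappa=(1,-1,0)$, so that $w_k(L)=\pm(1,1,0)$. Let $L'$ be the twin along $m\in\{(1,\pm1,\pm1)\}$. Then $k\in L'^\sharp$ if and only if $k-\frac23(k\cdot m)m\in\Z^3$, that is, if and only if $3$ divides $\kappa\cdot m$. This happens for $m=(1,1,\pm1)$, in which case $|w_k(L)\cdot m|=2$. It fails for $m=(1,-1,\pm1)$, in which case $w_k(L)\cdot m=0$.

Thus both sides of \eqref{flux} vanish unless $k\in L^\sharp\cap L'^\sharp$, and in that case both have absolute value $2/\sqrt3$. Since the twin graph has no cycles, the signs can be chosen successively so that \eqref{flux} holds.

Now consider an interface of $\Lambda$ outside $\partial Z$. If the normal components in \eqref{flux} are not zero, then $k\cdot\Lambda$ is defined on both sides. It takes the same value there, because the two lattices have a common point by Lemma \ref{lem:field}(a). So the normal component of the piecewise constant field $F$ jumps only on $\partial Z$, and there by at most $\sqrt2$.
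\end{proof}

\subsection{Propagation across scales}
For an integer $j\ge1$ we write $p\sim_jq$ if either $p,q\notin U$, or $p,q\in U$, the orientations $o(p),o(q)$ are equal or twins, and
$$
\Lambda(p)-\Lambda(q)\subset3^{-j}o(p)^\sharp .
$$
The failure of this relation at scale $r$ in a set $A$ is measured by
$$
\omega_j(r;A):=r^{-3}\big|\{(p,q)\in A\times A:\ |p-q|<r,\ p\not\sim_jq\}\big|,\qquad\omega_j(r):=\omega_j(r;\R^3).
$$
Suppose that $\dist(p,Z)>1$ and $|p-q|<1$. Then $p$ and $q$ are both outside $U$, or they lie in equal or adjacent slabs of a Barlow packing. By \eqref{three} we get $p\sim_1q$, and \eqref{defects} yields
\begin{equation}\label{base}
\omega_1(r)\le C\E\qquad\text{for }0<r\le1 .
\end{equation}

The idea of the next proof is that the admissible vectors in a coset $k_0+9\Z^3$ give conservation laws in the same direction, as long as only two twins are present. Taking differences, we control all three components of the translation. The other orientations are treated as an error by mollification.

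\begin{proposition}\label{prop:step}
There is an absolute constant $C_1\ge1$ such that for all $j\ge1$ and $0<\rho\le r$,
$$
\omega_{j+4}(r)\le C_1\frac{r^2}{\rho}\,\E+C_1\,\omega_j(\rho).
$$
\end{proposition}

\begin{proof}
For $z\in r\Z^3$ let $B:=B(z,2r)$ and $B^+:=B(z,C_2r)$, where $C_2$ is a large absolute constant fixed in Step 1. Put
$$
m:=\mu(B(z,C_0C_2r)),\qquad\Theta:=\frac{r^2}{\rho}m+\omega_j(\rho;B^+).
$$
Every pair of points at distance less than $r$ lies in one of the balls $B$, and the enlarged balls have bounded overlap. By \eqref{defects} it is therefore enough to prove
\begin{equation}\label{goal}
\big|\{(p,q)\in B\times B:p\not\sim_{j+4}q\}\big|\le Cr^3\Theta .
\end{equation}
Apply Proposition \ref{prop:local} to $B^+$. In case (i), \eqref{goal} follows at once. In case (ii) we choose coordinates so that $L=D_3$ and $L'=\sigma L$, where $\sigma:=\sigma_\nu$ and $\nu=(1,1,1)/\sqrt3$.

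\textbf{Step 1 (Straightening the laminate).} Let $J\subset\R$ be the set of heights $h$ for which $S(L,L')$ fills more than half of the disc $B^+\cap\{p\cdot\nu=h\}$. By \eqref{tangential} and the Poincar\'e inequality on these discs, $S(L,L')$ differs from $\{p\cdot\nu\in J\}$ in $B^+$ by a set of measure at most $Crm$. Hence there is $N\subset B^+$ with $|N|\le Crm$ such that, for $p\in B^+\setminus N$,
$$
o(p)=L'\ \text{ if }p\cdot\nu\in J,\qquad o(p)=L\ \text{ otherwise.}
$$
Let $u_1:=(1,-1,0)$ and $u_2:=(0,1,-1)$, which are roots of both $L$ and $L'$. Let $w:=(1,1,0)$ and $w':=-\sigma w$, so that $w\cdot\nu=w'\cdot\nu=2/\sqrt3$. Define
$$
\beta(s):=\chi_J\Big(z\cdot\nu+\frac{2s}{\sqrt3}\Big),\qquad
\Psi(y):=z+y_1u_1+y_2u_2+\int_0^{y_3}\big((1-\beta)w+\beta w'\big)\,ds .
$$
The map $\Psi:\R^3\to\R^3$ is bi-Lipschitz with absolute constants and has constant Jacobian. Fix a cube $Q$ centred at $0$, of side $Cr$, with $\Psi(Q)\supset B$, and then fix $C_2$ so that $\Psi(2Q)\subset B^+$. Put $N':=\Psi^{-1}(N)$. For $y\in2Q\setminus N'$, the orientation at $\Psi(y)$ is $L'$ if $\beta(y_3)=1$ and $L$ if $\beta(y_3)=0$.

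\textbf{Step 2 (Phases).} For $p\in B^+\setminus N$ pick $t(p)\in\Lambda(p)$, and for $k\in L^\sharp\cup L'^\sharp$ set
$$
\gamma_k(p):=3^{j+1}k\cdot t(p)\in\R/\Z .
$$
By \eqref{three}, scalar products of elements of $L^\sharp\cup L'^\sharp$ belong to $\frac13\Z$. So $\gamma_k(p)$ does not depend on the choice of $t(p)$, and for $p,q\in B^+\setminus N$,
\begin{equation}\label{imp1}
p\sim_jq\quad\Longrightarrow\quad\gamma_k(p)=\gamma_k(q).
\end{equation}
Let $\gamma:=(\gamma_{9e_1},\gamma_{9e_2},\gamma_{9e_3})$. If $\gamma(p)=\gamma(q)$, then $\Lambda(p)-\Lambda(q)\subset3^{-j-3}\Z^3$. Using \eqref{three} again,
\begin{equation}\label{imp2}
\gamma(p)=\gamma(q)\quad\Longrightarrow\quad p\sim_{j+4}q .
\end{equation}

\textbf{Step 3 (Transport of the phases).} Let $v_1:=(1,1,0)$ and $v_2:=(0,1,1)$, so that $v_a\perp u_a$. We consider five triples $(a,k_0,\alpha)$, where $\alpha$ is a function of $y_3$:
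$$
(3,\,u_1,\,1),\qquad\text{and}\qquad(a,\,v_a,\,1-\beta),\quad(a,\,\sigma v_a,\,\beta)\quad\text{for }a=1,2 .
$$
Fix one of them and take $k\in\{k_0,\,k_0+9e_1,\,k_0+9e_2,\,k_0+9e_3\}$. Since $9\Z^3\subset3L^\sharp\cap3L'^\sharp$, the vector $k$ is admissible. Up to a common sign, the pair $(w_k(L),w_k(L'))$ is
$$
(w,w'),\qquad(u_a,0),\qquad(0,u_a)
$$
for the three kinds of triple, respectively. In the first case we used $\sigma u_1=u_1$ and \eqref{flux}, and in the other two that $v_a\cdot(1,1,1)$ is not divisible by $3$. We fix the sign accordingly.

Let $\psi:\R/\Z\to\{-1,1\}$, and define $f:=\psi\circ\gamma_k\circ\Psi$ on $2Q\setminus N'$ and $f:=0$ on $N'$. Let $F$ be the field of Lemma \ref{lem:laws} with $\phi(s):=\psi(3^{j+1}s)$, and set $G:=(D\Psi)^{-1}F\circ\Psi$. As the Jacobian of $\Psi$ is constant, a change of variables in the weak formulation gives
$$
|\Div G|(2Q)\le Cm,\qquad|G|\le C,\qquad G=\alpha fe_a\quad\text{on }2Q\setminus N'.
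$$
Let $\zeta\ge0$ be a standard mollifier of radius $c\rho$, with $c$ so small that $|y-y'|\le c\rho$ implies $|\Psi(y)-\Psi(y')|<\rho$. For $g:=\zeta*(\alpha f)$ we have $\partial_ag=\zeta*\Div G-\Div\big(\zeta*(G-\alpha fe_a)\big)$ in $Q$, and hence
\begin{equation}\label{g1}
\int_Q|\partial_ag|\le Cm+C\frac{|N'|}{\rho}\le C\frac r\rho\,m .
\end{equation}
Moreover, with $\bar\alpha:=\zeta*\alpha$, \eqref{imp1} gives
\begin{equation}\label{g2}
\int_Q|g-\bar\alpha f|\le\int_Q\int\zeta(y-y')|f(y')-f(y)|\,dy'dy\le C|N'|+C\omega_j(\rho;B^+).
\end{equation}

Let $Y$ be a uniformly distributed random point of $Q$, and let $Y^a$ be obtained by resampling its $a$-th coordinate independently. In all five cases $\bar\alpha$ does not depend on $y_a$. By \eqref{g1} and \eqref{g2},
$$
\mathbb E\big[\bar\alpha(Y)\,|f(Y)-f(Y^a)|\big]\le Cr^{-3}\Theta .
$$
The function $\gamma_k$ takes finitely many values. We average the last inequality over independent uniform signs $\psi$ on these values. Outside an event of probability $Cr^{-3}\Theta$ we then have $Y,Y^a\notin N'$ and
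\begin{equation}\label{event}
\bar\alpha(Y)\ge\tfrac12\quad\Longrightarrow\quad\gamma_k(\Psi(Y))=\gamma_k(\Psi(Y^a)).
\end{equation}

\textbf{Step 4 (Conclusion).} Since $\gamma_{9e_i}=\gamma_{k_0+9e_i}-\gamma_{k_0}$, the four choices of $k$ give \eqref{event} with $\gamma$ in place of $\gamma_k$. For $a=3$ we have $\bar\alpha=1$. For $a=1,2$ the weights $\bar\alpha$ of the two triples add up to $1$, so at each point one of them is at least $1/2$. Hence, for every $a$, outside an event of probability $Cr^{-3}\Theta$ we have $Y,Y^a\notin N'$ and $\gamma(\Psi(Y))=\gamma(\Psi(Y^a))$. Resampling the three coordinates one after the other, we get the same statement for two independent uniform points of $Q$. Together with \eqref{imp2} and $\Psi(Q)\supset B$, this proves \eqref{goal}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:orient}]
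Take $L_1,\dots,L_M$ from Proposition \ref{prop:volume}. Let $\{x,y\}$ be a contact with $x-y\notin\bigcup_iL_i$ and $\dist(x,Z)>1$. By Lemma \ref{lem:field}(b), one half of the Voronoi cell of $x$ lies in $U\setminus\bigcup_iU_{L_i}$. These halves are disjoint and have volume $1$, so there are at most $C\E^{3/2}M^{-1/2}$ such points $x$. By \eqref{defects}, at most $C\E\le C\E^{3/2}M^{-1/2}$ points of $X$ are within distance $1$ of $Z$. Each point belongs to at most twelve contacts, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Apply Section \ref{sec:field} to $X_n$ and rescale lengths by $n^{-1/3}$. We obtain sets $U^n$, $U^n_L$ and measures $\mu_n$ of mass at most $CK$. For each $n$ list the orientations by decreasing $|U_L^n|$ as $L_n^1,L_n^2,\dots$, completing the list with distinct orientations that do not occur. Proposition \ref{prop:volume} gives
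\begin{equation}\label{tight}
\sum_{i>M}|U^n_{L_n^i}|\le CK^{3/2}M^{-1/2}\qquad\text{for all $n$ and $M$.}
\end{equation}
By Lemma \ref{lem:field}(a), $|D\chi_{U^n}|\le\mu_n$. Passing to a diagonal subsequence, we may assume that $\mu_n\stackrel{*}{\rightharpoonup}\mu_\infty$, that $\chi_{U^n}\to\chi_\Omega$ in $L^1_{\rm loc}$, that $\chi_{U^n_{L_n^i}}\stackrel{*}{\rightharpoonup}\theta_i$ in $L^\infty$, and that $L_n^i\to L^i$. We may also assume that, for all $i,j,l$, the properties ``$L_n^i,L_n^j$ are twins'' and ``there is a simple path from $L_n^i$ to $L_n^l$ through $L_n^j$'' are eventually independent of $n$, and that the twinning axes converge.

By Lemma \ref{lem:field}(b), away from the defect set each half-cell of volume $1$ corresponds to four tetrahedra of the same orientation, and each tetrahedron has four vertices. By \eqref{defects}, the part near the defect set is negligible after scaling. Hence $\lambda_{X_n}^{L_n^i}\stackrel{*}{\rightharpoonup}\theta_i/2$. In the same way the empirical measures of $X_n$ converge to $\chi_\Omega/2$.

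Assertion (i) follows from \eqref{tight}. Also by \eqref{tight}, the characteristic functions of the rescaled branches $S(L_n^i,L_n^j)$ converge weakly* to $\sum_{l\in I}\theta_l$. So (iii) follows from \eqref{tangential}.

To prove (ii), note that almost every $z$ is a Lebesgue point of all the $\theta_i$ and satisfies $\mu_\infty(B(z,r))=O(r^3)$ as $r\to0$. Suppose that $\theta_i(z),\theta_j(z)>0$ with $i\ne j$. For small $r$, the integrals of $\theta_i$ and of $\theta_j$ over $B(z,r)$ both exceed $C_0r\mu_\infty(B(z,2C_0r))$. Proposition \ref{prop:local} is scale invariant. For large $n$ it can therefore hold on $B(z,r)$ only through alternative (ii), with the pair $\{L_n^i,L_n^j\}$. Thus $i$ and $j$ are adjacent. Since the twin graph has no triangles, at most two of the values $\theta_i(z)$ are positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:position}]
Let $R:=n/\E\le n$, let $\xi:=c_0\varepsilon^2$ with a small absolute constant $c_0\le1/2$, and let $r:=\xi R$. We show that $Cn/r^3=C\xi^{-3}\E^3/n^2$ lattices suffice. If $r\le1$ we take $j=1$ and one lattice through each point. So assume $r>1$.

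\textbf{Step 1 (Iteration).} Set $\xi_i:=\xi^{(3/2)^i}$ and $\rho_i:=\xi_iR$. Then $\rho_0=r$ and $\E\rho_i^2/\rho_{i+1}=n\xi_i^{1/2}$. Let $\ell\ge1$ be the first index with $\rho_\ell\le1$, and put $j:=1+4\ell$. Since $\rho_{\ell-1}>1$, we have $\E<n\xi_{\ell-1}$. Applying Proposition \ref{prop:step} $\ell$ times and then \eqref{base}, we get
$$
\omega_j(r)\le n\sum_{i=0}^{\ell-1}C_1^{i+1}\xi_i^{1/2}+CC_1^{\ell}\E
\le Cn\xi^{1/2}\sum_{i=0}^\infty C_1^{i+1}2^{-((3/2)^i-1)/2}\le Cn\xi^{1/2}.
$$
The inequality $\rho_{\ell-1}>1$ also gives $(3/2)^{\ell-1}\le\log_2R$. As $81<(3/2)^{11}$, it follows that $3^j=243\cdot81^{\ell-1}\le C(\log n)^{11}$.

\textbf{Step 2 (Choice of the lattices).} Tile $\R^3$ by cubes $Q$ of side $r/2$, and let $b(Q)$ be the measure of the set of pairs $(p,q)\in Q\times Q$ with $p\not\sim_jq$. Then $\sum_Qb(Q)/|Q|\le8\omega_j(r)$.

If $|U\cap Q|<|Q|/2$, then $|U\cap Q|\le2b(Q)/|Q|$, and we discard $U\cap Q$. There are at most $Cn/r^3$ other cubes. In each of them we can choose $p_Q\in U\cap Q$ such that $\{q\in Q:p_Q\not\sim_jq\}$ has measure at most $2b(Q)/|Q|$, and we discard this set. For the remaining $q\in Q$ we have
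$$
\Lambda(q)\subset\Gamma_Q:=\Lambda(p_Q)+3^{-j}o(p_Q)^\sharp ,
$$
and $\Gamma_Q$ is an isometric copy of $3^{-j}\Z^3$.

The discarded set has measure at most $16\omega_j(r)$. By Lemma \ref{lem:field}(b), if $x\in X$ satisfies $\dist(x,Z)>1$ and lies in no $\Gamma_Q$, then its Voronoi cell has been discarded up to a null set. So the number of points of $X$ outside $\bigcup_Q\Gamma_Q$ is at most $8\omega_j(r)+C\E\le Cn\xi^{1/2}$. This is at most $\varepsilon n$ if $c_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (i), let $M:=\lceil C\varepsilon^{-2}\rceil$ with $C$ large. If $M\le\E$, apply Theorem \ref{thm:orient} and \eqref{ground}. Otherwise apply it with $\E$ orientations, and add the directions of the remaining contacts, of which there are at most $C\E\le CM$.

For (ii), Theorem \ref{thm:position} with $\varepsilon=1/2$ and \eqref{ground} give an absolute constant $\eta\in(0,1)$ and a copy of $3^{-j}\Z^3$ containing at least $\eta n$ points of $X$. Choose $k_*$ with $|k_*|=3^j$ such that $k_*\cdot(x-y)\in\Z$ for all $x,y$ in that copy. Let $H:=\lceil2/\eta^2\rceil$. The Fej\'er kernel $\sum_{|l|<H}(1-|l|/H)e^{2\pi ils}$ is nonnegative and equals $H$ for $s\in\Z$. Summing it at $s=k_*\cdot(x-y)$ over $x,y\in X$, we obtain
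$$
\sum_{|l|<H}\Big(1-\frac{|l|}H\Big)\Big|\sum_{x\in X}e^{2\pi ilk_*\cdot x}\Big|^2\ge H\eta^2n^2 .
$$
The term $l=0$ equals $n^2\le H\eta^2n^2/2$, and the other weights add up to $H-1$. Hence (ii) holds with $k=lk_*$ for some $0<|l|<H$ and $c=\eta^2/2$.
\end{proof}

\appendix
\section{Auxiliary results}

The first lemma is known in equivalent forms \cite{Sw,RMRK}. We include its short proof.

\begin{lemma}\label{lem:tree}
Each component of the twin graph is a $4$-regular tree.
\end{lemma}

\begin{proof}
Let $m_1,\dots,m_4$ be the vectors $(1,\pm1,\pm1)$ and let $\sigma_i:=I-\frac23m_i\otimes m_i$. A walk from $gD_3$ that never uses the same axis twice in a row ends at $g\sigma_{i_1}\cdots\sigma_{i_l}D_3$, with consecutive indices distinct. Modulo $3$ we have $3\sigma_i\equiv m_i\otimes m_i$, and $m_i\cdot m_{i'}=\pm1$ for $i\ne i'$. Therefore
$$
3^l\sigma_{i_1}\cdots\sigma_{i_l}\equiv\pm m_{i_1}\otimes m_{i_l}\not\equiv0\pmod3 .
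$$
For $l\ge1$ the product is thus not an integer matrix, and it does not preserve $D_3$. So no such walk is closed.
\end{proof}

We use the following result of Hales \cite{Ha}, whose proof is computer assisted (see also \cite{BS}). The \emph{fcc and hcp patterns} are the two arrangements of twelve neighbours that occur in Barlow packings.

\begin{theorem}[Hales]\label{thm:hales}
Let $X$ be a packing.
\begin{itemize}
\item[(a)] If $x\in X$ and each of its neighbours have twelve neighbours, then the neighbours of $x$ form the fcc or the hcp pattern.
\item[(b)] If every point of $X$ has twelve neighbours, then $X$ is a Barlow packing.
\end{itemize}
\end{theorem}

Part (b) is the main result of \cite{Ha}, and (a) is the local statement from which it is derived there. Namely, by \cite[Lemma 1]{Ha} a point with twelve neighbours is at distance at least $1.26\sqrt2$ from all its non-neighbours, and \cite{Ha} classifies the arrangements of twelve neighbours with this separation property.

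\begin{lemma}\label{lem:local}
There is an absolute constant $r_0$ with the following property. If $X$ is a packing, $x\in X$, and all points of $X\cap B(x,r_0)$ have twelve neighbours, then $X$ coincides in $B(x,6)$ with a Barlow packing.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $X_l$, with $x=0$, for radii tending to infinity. By Theorem \ref{thm:hales}(a), after applying isometries and passing to a subsequence, the neighbours of $0$ are the same for all $l$.

In both patterns every contact belongs to a triangle of contacts. So, if the pattern at a point is known, then two non-collinear vectors of the pattern at each of its neighbours are known, which leaves finitely many possibilities for the latter. By induction, for each $d$ and all large $l$, the set of points of $X_l$ joined to $0$ by at most $d$ contacts belongs to a finite list. Along a diagonal subsequence each of these sets is eventually constant.

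Their union $P$ is a packing in which every point has twelve neighbours, hence a Barlow packing. For large $l$ we have $P\cap B(0,8)\subset X_l$. Every point of $X_l\cap B(0,6)$ is within distance $1<\sqrt2$ of a point of $P\cap B(0,8)$, and so equals it. Thus $X_l$ and $P$ coincide in $B(0,6)$, a contradiction.
\end{proof}

\end{document}
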